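\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\spn}{span}

\title{The Graham--H\"aggkvist Conjecture with bounded multiplicity:\\
Stationary embeddings of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k$ there is a number $\lambda$ with the following property. If $T$ is a tree with $k$ edges and $G$ is a graph of minimum degree at least $k$, then there is a family of embeddings of $T$ in $G$ in which each edge of $T$ is mapped to each edge of $G$, in each direction, exactly $\lambda$ times. Hence the Graham--H\"aggkvist Conjecture on decomposing regular graphs into trees holds once the edges are given a multiplicity that depends only on $k$. Regularity is not needed, and the degree bound is best possible. The result extends to oriented trees and to tight trees in hypergraphs.

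For an arbitrary graph $G$, the same method gives a sharp bound on the number of edges at which an embedding of $T$ cannot be started. Only vertices of small degree contribute to this bound, and the Erd\H os--S\'os Theorem is a limiting case.
\end{abstract}

\bigskip\noindent
{\bf Mathematics Subject Classification:} 05C70 (primary), 05C05, 05C35 (secondary).\\
{\bf Keywords:} tree embedding; graph decomposition; Graham--H\"aggkvist Conjecture; Erd\H os--S\'os Theorem; exterior algebra.

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper asks where in a host graph the copies of a given tree can be placed. A tree with $k$ edges embeds greedily in any graph of minimum degree at least $k$. However, the greedy procedure has to avoid the vertices it has already used, and this may push it into an atypical part of the graph. The following conjecture predicts that in regular graphs the copies can still be spread out perfectly.

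\begin{conjecture}[Graham--H\"aggkvist Conjecture~\cite{Hag}]\label{conj:GH}
Let $T$ be a tree with $k$ edges. Then every $2k$-regular graph, and every $k$-regular bipartite graph, has an edge-decomposition into copies of $T$.
\end{conjecture}

The case of $K_{2k+1}$ is Ringel's Conjecture, proved for large $k$ by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and by Keevash and Staden~\cite{KS}. In general it is easy to decompose the host into homomorphic images of $T$, and the difficulty is to make the homomorphisms injective. Bensmail, Harutyunyan, Le, Merker and Thomass\'e~\cite{BHLMT} carried out such a repair in their proof of the Bar\'at--Thomassen Conjecture, for degrees much larger than $k$. For paths, Li~\cite{Li} showed that every graph has a double cover by paths in which each vertex occurs exactly twice as an end. Bondy~\cite{Bon} conjectured that in a $k$-regular graph all these paths can be given length $k$.

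Our main result solves these problems up to a bounded multiplicity, for every $k$, every tree and every host.

\begin{theorem}[Main result]\label{thm:main}
For every $k\ge1$ there is a positive integer $\lambda$ such that the following holds. Let $T$ be a tree with $k$ edges and let $G$ be a graph of minimum degree at least $k$. Then there is a multiset of embeddings of $T$ in $G$ such that, for each edge $ab$ of $T$ and each ordered pair $(u,v)$ with $uv\in E(G)$, exactly $\lambda$ of them map $a$ to $u$ and $b$ to $v$.

In particular, the multigraph obtained by taking each edge of $G$ with multiplicity $2k\lambda$ decomposes into copies of $T$.
\end{theorem}

The graph $K_k$ shows that the degree bound cannot be lowered. A random member of the multiset is a \emph{stationary embedding}: it is always injective, and yet each edge of $T$ lands on a uniformly random edge of $G$, as it would under a stationary random walk indexed by $T$. So, for any weighting of $E(G)$, some copy of $T$ has at least $k$ times the average weight. Likewise, each edge of $T$ may be given its own set of forbidden images. If these sets contain fewer than $2e(G)$ ordered pairs in total, then some embedding avoids them all.

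Control over location is also central when some vertices have small degree. This is the situation of the Loebl--Koml\'os--S\'os Conjecture, which asks for degree $k$ at only half of the vertices. In their approximate solution of that conjecture, Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi keep an embedding away from a bad set by discarding its iterated \emph{shadows}~\cite[Section~3.1]{HKPSSS}. The general bound on the size of a shadow depends on the maximum degree and is exponential in the number of steps one looks ahead. Our second result looks ahead through the whole tree, with neither dependence.

\begin{theorem}\label{thm:rooted}
Let $N\ge k\ge1$ be integers, let $T$ be a tree with $k$ edges, and let $ab\in E(T)$. In any graph $G$, the number of ordered pairs $(u,v)$ with $uv\in E(G)$ for which no embedding of $T$ maps $a$ to $u$ and $b$ to $v$ is at most
\[
\frac{k-1}{N-k+1}\sum_{v\in V(G)}\max\{N-\deg(v),0\}\;.
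\]
\end{theorem}

For every $N$, equality holds for the disjoint union of copies of $K_k$ and a graph of minimum degree at least $N$. Letting $N\to\infty$ shows that a $T$-free graph on $n$ vertices has at most $(k-1)n/2$ edges. This is the Erd\H os--S\'os Theorem, recently proved by the model GPT-6 Astra (see~\cite{RS,Woo}). What is new for finite $N$ is that vertices of degree at least $N$ contribute nothing. For instance, the choice $N=\lceil(1+\alpha)k\rceil$ gives the following.

\begin{corollary}
Let $\alpha>0$, and suppose that all but $s$ vertices of $G$ have degree at least $(1+\alpha)k$. Let $a$ be a vertex of a tree $T$ with $k$ edges. Then all but at most $s/\alpha$ of the vertices of degree at least $(1+\alpha)k$ are the image of $a$ in some embedding of $T$.
\end{corollary}

We do not prove Conjecture~\ref{conj:GH} itself, and our $\lambda$ is very large. Nor do we settle the exact Loebl--Koml\'os--S\'os Conjecture, which was the starting point of this work.

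In the proofs, the vertices of $G$ are represented by vectors in general position, and a partial copy of $T$ by the exterior product of its vectors. The dimension is chosen so that closed neighbourhoods contain bases. A collection of partial copies is measured by the dimension of its span. This does not depend on a basis, so each vertex of $G$ can compute it in the basis given by its own neighbours.

Several ingredients come from earlier work. Certifying disjointness by exterior products goes back to Lov\'asz~\cite{Lov}, and was used for detecting paths by Brand, Dell and Husfeldt~\cite{BDH}. Lemma~\ref{lem:LYM} is an exterior version of the local LYM inequality, proved by leading monomials as in the work of Scott and Wilmer~\cite{SW}. The exchange of blocks in Lemma~\ref{lem:product} is taken from the proof of the Erd\H os--S\'os Theorem.

\medskip
Section~\ref{sec:notation} collects notation and standard facts, and Section~\ref{sec:setting} contains the basic dimension inequalities. In Section~\ref{sec:spread} we state the general form of our result, Theorem~\ref{thm:general}, and deduce Theorem~\ref{thm:main} from it. Its proof is prepared by three lemmas in Section~\ref{sec:balanced} and is given in Section~\ref{sec:obtaining}. Section~\ref{sec:small} proves Theorem~\ref{thm:rooted}.

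\section{Notation and basic facts}\label{sec:notation}

\subsection{General notation}
We write $[n]=\{1,\ldots,n\}$. Graphs and hypergraphs are finite and simple. An \emph{embedding} is an injective map that sends edges to edges. In an $r$-uniform hypergraph $H$, the degree $\deg(f)$ of an $(r-1)$-set $f$ is the number of edges containing it, and $\partial H$ consists of the $(r-1)$-sets of positive degree.

A \emph{family} is a finite multiset, whose repeated members are treated as different objects. A \emph{distribution} is a probability distribution on a finite set. It has \emph{denominator $q$} if all its values are integer multiples of $1/q$.

\subsection{Tight trees}\label{ssec:trees}
Let $r\ge2$. A \emph{tight $r$-tree} is an $r$-uniform hypergraph $T$ without isolated vertices whose edges can be listed as $e_1,\ldots,e_k$ in the following way. For each $j\ge2$ there are a vertex $a_j\in e_j$ that lies in no earlier edge and an index $p(j)<j$ such that
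\[
f_j:=e_j\setminus\{a_j\}\subseteq e_{p(j)}\;.
\]
Thus $T$ has $k+r-1$ vertices. Tight $2$-trees are ordinary trees, and there any edge can serve as $e_1$.

We fix such a list, and write $b_j$ for the unique vertex of $e_{p(j)}\setminus f_j$. We call $j$ a \emph{child} of $p(j)$, and set
\[
D_j:=\{a_i : i\text{ is a proper descendant of }j\}\;.
\]
Then $D_j$ is disjoint from $e_j$, and it is the disjoint union of the sets $\{a_i\}\cup D_i$ over the children $i$ of $j$. Every edge indexed by a descendant of $j$ lies in $e_j\cup D_j$. Also, $D_1=V(T)\setminus e_1$.

\subsection{Exterior algebra}
Let $W$ be a real vector space with a basis $w_1,\ldots,w_n$. The exterior algebra $\Lambda W$ has a basis consisting of the products $w_A=\bigwedge_{i\in A}w_i$ for $A\subseteq[n]$. The \emph{leading set} of a non-zero $x\in\Lambda W$ is the set $A$ that maximizes $\sum_{i\in A}2^i$ among those for which $w_A$ occurs in $x$. For a subspace $F$, let $\LL(F)$ be the collection of leading sets of its non-zero elements.

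\begin{fact}\label{fact:leading}
Elements with distinct leading sets are linearly independent, and $|\LL(F)|=\dim F$. If $x$ and $y$ have disjoint leading sets $A$ and $B$, then $x\wedge y$ has leading set $A\cup B$.
\end{fact}

The first sentence is Gaussian elimination. The second holds because $\sum_{i\in A}2^i$ is additive over disjoint unions.

A non-zero vector $w\in W$ gives two linear maps,
\[
\pi_w:\Lambda W\to\Lambda(W/w)\qquad\text{and}\qquad
\iota_w:\Lambda(W/w)\to\Lambda W\;.
\]
The first is the quotient map. The second lifts an element to $\Lambda W$ and multiplies it by $w$. It is well defined and injective.

A \emph{graded space} is a direct sum $W=W_1\oplus\dots\oplus W_\ell$. We only use bases of $W$ that are unions of bases of the summands. Let $\bt=(t_1,\ldots,t_\ell)$, with $0\le t_c\le\dim W_c$. A set $A$ has \emph{profile} $\bt$ if it indexes exactly $t_c$ basis vectors of $W_c$ for each $c$. The span $\Lambda^{\bt}W$ of the corresponding products $w_A$ does not depend on the basis.

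For a subspace $F$ of a non-zero ambient space $E$, we write
\[
\rho(F):=\frac{\dim F}{\dim E}\;.
\]
The ambient space will be of the form $\Lambda^{\bt}W$ and will be clear from the context.

\subsection{Matroids}
We need two classical results, the description of the base polytope of a matroid and the theorem on sums of polymatroids. See~\cite{Edm} or~\cite[Chapters~40 and~44]{Sch}. We write $x(S)=\sum_{y\in S}x(y)$.

\begin{fact}\label{fact:base}
Let $R$ be the rank function of a matroid on a finite set $\Omega$. A vector $x\in\RR_{\ge0}^\Omega$ is a convex combination of indicator vectors of bases if and only if $x(\Omega)=R(\Omega)$ and $x(S)\le R(S)$ for all $S\subseteq\Omega$.
\end{fact}

\begin{fact}\label{fact:sum}
Let $R_1,\ldots,R_N$ be non-decreasing submodular functions on the subsets of a finite set $\Omega$, all vanishing on $\emptyset$. Suppose that $x\in\RR_{\ge0}^\Omega$ satisfies $x(S)\le\sum_iR_i(S)$ for all $S$. Then $x=\sum_ix_i$, where $x_i\in\RR_{\ge0}^\Omega$ and $x_i(S)\le R_i(S)$ for all $i$ and $S$.
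\end{fact}

\section{Dimension inequalities and a common setting}\label{sec:setting}

\subsection{Dimension inequalities}
The map $\iota_w$ will record that a neighbour $w$ is used, and $\pi_w$ that it is avoided. The effect of both can be read off from the leading sets.

\begin{fact}\label{fact:count}
Let $w_1,\ldots,w_n$ be a basis of $W$ and let $F$ be a subspace of $\Lambda W$. For each $i\in[n]$,
\[
\dim\iota_{w_i}^{-1}(F)\le\big|\{A\in\LL(F):i\in A\}\big|
\quad\text{and}\quad
\dim\pi_{w_i}(F)\ge\big|\{A\in\LL(F):i\notin A\}\big|\;.
\]
\end{fact}
\begin{proof}
The map $\iota_{w_i}$ identifies $\iota_{w_i}^{-1}(F)$ with a subspace of $F$ all of whose leading sets contain $i$. The map $\pi_{w_i}$ erases the terms $w_A$ with $i\in A$, so it preserves each leading set that avoids $i$. Both bounds now follow from Fact~\ref{fact:leading}.
\end{proof}

\begin{lemma}\label{lem:LYM}
Let $W$ be a graded space, let $w_1,\ldots,w_N$ be a basis of one summand $W_c$, and let $F$ be a subspace of $\Lambda^{\bt}W$.
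\begin{enumerate}[(a)]
\item If $t_c\ge1$, then $\frac1N\sum_{i=1}^N\rho\big(\iota_{w_i}^{-1}(F)\big)\le\rho(F)$.
\item If $t_c<N$, then $\frac1N\sum_{i=1}^N\rho\big(\pi_{w_i}(F)\big)\ge\rho(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $w_1,\ldots,w_N$ to a basis of $W$. Each set of $\LL(F)$ contains exactly $t_c$ elements of $[N]$. By Fact~\ref{fact:count}, the dimensions of the subspaces in~(a) add up to at most $t_c\dim F$, and those in~(b) add up to at least $(N-t_c)\dim F$. The ambient spaces have dimension $\frac{t_c}N\dim\Lambda^{\bt}W$ in~(a) and $\frac{N-t_c}N\dim\Lambda^{\bt}W$ in~(b).
\end{proof}

Note that the right-hand sides do not involve the basis. We shall apply~(a) and~(b) with two different bases.

\subsection{A common setting}
We allow the vertices to have types, in order to get the best bounds for bipartite hosts. A single type suffices for Theorem~\ref{thm:main}.

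\begin{setting}\label{set:main}
Let $T$ be a tight $r$-tree with $k$ edges, with the notation of Section~\ref{ssec:trees}, and let $V$ be a finite set. Each element of $V(T)$ and of $V$ has a \emph{type} in $[\ell]$. All maps from subsets of $V(T)$ to $V$ are required to preserve types. For $j\ge2$ and $a\in\{a_j,b_j\}$, let $N_j(a)$ be the number of vertices of $V(T)\setminus f_j$ that have the same type as $a$.

Let $n_c$ be the number of vertices of $T$ of type $c$. Set $W_c:=\RR^{n_c}$ and $W:=\bigoplus_cW_c$. Choose distinct reals $z_x$ for $x\in V$, and for $x$ of type $c$ set
\[
\xi_x:=(1,z_x,\ldots,z_x^{n_c-1})\in W_c\;.
\]
For $X\subseteq V$, the graded space $W/X$ is the quotient of $W$ by $\spn\{\xi_x:x\in X\}$.
\end{setting}

By the Vandermonde determinant, the vectors of any $n_c$ or fewer distinct elements of type $c$ are linearly independent. If there is only one type, then $N_j(a)=k$.

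\section{Spread families}\label{sec:spread}

\subsection{The general theorem}
Our general theorem starts from maps that may be far from injective. It only requires that each step, in either direction, has as many options as the greedy procedure would need.

\begin{definition}[\bf Spread family]\label{def:spread}
In Setting~\ref{set:main}, a non-empty family $\Phi$ of maps $V(T)\to V$ is \emph{spread} if the following hold.
\begin{enumerate}[(i)]
\item Each $\phi\in\Phi$ is injective on each edge of $T$.
\item Let $j\ge2$ and $a\in\{a_j,b_j\}$. Let $g:f_j\to V$, and let $\Phi_g$ consist of the members of $\Phi$ that extend $g$. Then for each $x\in V$, at most $|\Phi_g|/N_j(a)$ members of $\Phi_g$ map $a$ to $x$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:general}
For every $k$ there is a positive integer $\lambda=\lambda(k)$ such that, in Setting~\ref{set:main}, for each spread family $\Phi$ there is a family $\Psi$ of injective maps $V(T)\to V$ with
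\[
\big|\{\psi\in\Psi:\psi|_{e_j}=g\}\big|=\lambda\cdot\big|\{\phi\in\Phi:\phi|_{e_j}=g\}\big|
\]
for every $j\in[k]$ and every $g:e_j\to V$.
\end{theorem}

\subsection{Consequences}
Theorem~\ref{thm:main} is the case $r=2$ of part~(a) below.

\begin{corollary}
Let $T$ have $k$ edges and let $\lambda=\lambda(k)$. In each of the following cases there is a family of embeddings of $T$ in which every edge of $T$ takes every admissible position exactly $\lambda$ times.
\begin{enumerate}[(a)]
\item $T$ is a tight $r$-tree, and the host $H$ is an $r$-uniform hypergraph with $\deg(f)\ge k$ for all $f\in\partial H$. The admissible positions of an edge are its bijections onto edges of $H$.
\item $T$ is a tree with colour classes $A$ and $B$. The host is bipartite with classes $X$ and $Y$, and its degrees are at least $|B|$ on $X$ and at least $|A|$ on $Y$. The admissible positions are the edges of the host, with the end in $A$ mapped to $X$.
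\item $T$ is an oriented tree. The host is a digraph without loops or parallel arcs in which each vertex has equal in-degree and out-degree, at least $k$. The admissible positions are the arcs.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume that the host has an edge. By Theorem~\ref{thm:general}, it suffices to find a spread family in which every edge of $T$ takes every admissible position exactly once, and no other position.

For~(a), use one type. Partition $V(T)$ into $r$ classes by putting the vertices of $e_1$ in different classes and each $a_j$ in the class of $b_j$. Every edge of $T$ meets every class. For each ordered edge $(x_1,\ldots,x_r)$ of $H$, take the map that sends the $i$th class to $x_i$ for all $i$. Each non-empty $\Phi_g$ has $\deg(g(f_j))\ge k$ members, and these take distinct values at $a_j$ and at $b_j$.

For~(b), use the types $A\cup X$ and $B\cup Y$. For each edge $xy$ with $x\in X$, take the map that sends $A$ to $x$ and $B$ to $y$. Here $N_j(a)$ is the size of the colour class of $a$, so the same argument applies.

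For~(c), use one type. Start with one map on $e_1$ for each arc. When we come to $e_j$, the number of maps that send the vertex of $f_j$ to a given vertex $x$ equals the in-degree, and the out-degree, of $x$. Extend these maps using each out-arc of $x$ once, or each in-arc once, according to the direction of $e_j$. Again each non-empty $\Phi_g$ has at least $k$ members, with distinct values at $a_j$ and at $b_j$.
\end{proof}

\section{Balanced distributions}\label{sec:balanced}

We shall build random partial embeddings from the leaves towards the root. This section introduces the invariant that we maintain, and shows that three operations preserve it.

\begin{definition}[\bf Balanced distribution]
Let $E$ be a non-zero finite-dimensional space, let $\Omega$ be a finite set, and let $\omega:\Omega\to E$. A distribution $\nu$ on $\Omega$ is \emph{balanced for $\omega$} if
\[
\nu\big(\omega^{-1}(F)\big)\le\rho(F)\qquad\text{for every subspace $F\subseteq E$.}
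\]
\end{definition}

Equivalently, $\nu(S)\le\rho(\spn\omega(S))$ for all $S\subseteq\Omega$. Call a subset of $\Omega$ an \emph{$\omega$-basis} if $\omega$ maps it bijectively onto a basis of $E$. By Fact~\ref{fact:base}, the balanced distributions are exactly the convex combinations of uniform distributions on $\omega$-bases. In particular, an average of balanced distributions is balanced, and $\omega$ does not vanish anywhere on the support of a balanced distribution.

In the next three lemmas, $W$ is an arbitrary graded space.

\begin{lemma}[Joining]\label{lem:join}
Let $w_1,\ldots,w_N$ be a basis of $W_c$, let $t_c\ge1$, and let $\bt'$ arise from $\bt$ by lowering $t_c$ by one. For $i\in[N]$, let $\nu_i$ be balanced for $\omega_i:\Omega_i\to\Lambda^{\bt'}(W/w_i)$, where the sets $\Omega_i$ are disjoint. Then $\frac1N\sum_i\nu_i$ is balanced for the map to $\Lambda^{\bt}W$ that equals $\iota_{w_i}\circ\omega_i$ on $\Omega_i$.
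\end{lemma}
\begin{proof}
The preimage of a subspace $F$ has probability at most $\frac1N\sum_i\rho(\iota_{w_i}^{-1}(F))$. This is at most $\rho(F)$ by Lemma~\ref{lem:LYM}(a).
\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Let $w_1,\ldots,w_N$ be a basis of $W_c$, let $t_c<N$, and let $\nu$ be balanced for $\omega:\Omega\to\Lambda^{\bt}W$. Then $\nu=\frac1N\sum_i\nu_i$, where each $\nu_i$ is a distribution that is balanced for $\pi_{w_i}\circ\omega$.
\end{lemma}
\begin{proof}
Set $R_i(S):=\rho\big(\pi_{w_i}(\spn\omega(S))\big)$. This is a positive multiple of a matroid rank function. By Lemma~\ref{lem:LYM}(b), for every $S\subseteq\Omega$,
\[
N\nu(S)\le N\rho(\spn\omega(S))\le\sum_{i=1}^NR_i(S)\;.
\]
Fact~\ref{fact:sum} gives $N\nu=\sum_i\nu_i$ with $\nu_i\ge0$ and $\nu_i(S)\le R_i(S)$ for all $S$. Each $\nu_i$ has total mass at most $1$, and the masses add up to $N$. So each $\nu_i$ is a distribution, and it is balanced.
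\end{proof}

The third lemma deals with the branching of the tree. Independent choices would not do, since two branches chosen independently may intersect.

\begin{lemma}[Coupling]\label{lem:couple}
Suppose that $s_c+t_c\le\dim W_c$ for all $c$. Let $\nu$ be balanced for $\omega:\Omega\to\Lambda^{\bs}W$, and let $\nu'$ be balanced for $\omega':\Omega'\to\Lambda^{\bt}W$. Then some distribution on $\Omega\times\Omega'$ with marginals $\nu$ and $\nu'$ is balanced for the map
\[
\omega^*(x,y):=\omega(x)\wedge\omega'(y)\in\Lambda^{\bs+\bt}W\;.
\]
\end{lemma}
\begin{proof}
For each $\omega^*$-basis, consider the pair of marginals of the uniform distribution on it. We have to show that $(\nu,\nu')$ lies in the convex hull of these pairs. By the separation theorem, it suffices to find, for arbitrary functions $\alpha:\Omega\to\RR$ and $\beta:\Omega'\to\RR$, an $\omega^*$-basis on which $\alpha(x)+\beta(y)$ has mean at least $\mathbf E_\nu\alpha+\mathbf E_{\nu'}\beta$.

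Since $\nu$ is balanced, there is an $\omega$-basis $x_1,\ldots,x_d$ on which $\alpha$ has mean at least $\mathbf E_\nu\alpha$. Order it so that $\alpha(x_1)\ge\dots\ge\alpha(x_d)$, and fix a basis of $W$. By subtracting from each $\omega(x_i)$ a suitable combination of the earlier vectors, we obtain $d$ vectors with distinct leading sets. There are exactly $d$ sets of profile $\bs$, so each of them occurs once. If the vector obtained from $\omega(x_i)$ has leading set $A$, we call it $u_A$ and set $\alpha_A:=\alpha(x_i)$. Then
\begin{equation}\label{eq:span}
u_A\in\spn\{\omega(x):\alpha(x)\ge\alpha_A\}\;,
\end{equation}
and the numbers $\alpha_A$ have mean at least $\mathbf E_\nu\alpha$. In the same way we get vectors $u'_B$ and numbers $\beta_B$ for the sets $B$ of profile $\bt$.

For each set $C$ of profile $\bs+\bt$, choose a partition $C=A(C)\cup B(C)$ into sets of profiles $\bs$ and $\bt$ that maximizes $\alpha_{A(C)}+\beta_{B(C)}$. If a uniformly random $C$ is partitioned uniformly at random, then each part is uniform among the sets of its profile. Hence the mean of $\alpha_{A(C)}+\beta_{B(C)}$ over all $C$ is at least $\mathbf E_\nu\alpha+\mathbf E_{\nu'}\beta$.

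By Fact~\ref{fact:leading}, the vector $u_{A(C)}\wedge u'_{B(C)}$ has leading set $C$. So these vectors form a basis of $\Lambda^{\bs+\bt}W$, and their determinant is non-zero. Expand it multilinearly, using~\eqref{eq:span} and its analogue for $u'_B$. Some term is non-zero. This term provides pairs $(x_C,y_C)$ that form an $\omega^*$-basis and satisfy $\alpha(x_C)\ge\alpha_{A(C)}$ and $\beta(y_C)\ge\beta_{B(C)}$, as required.
\end{proof}

The following observation will make $\lambda$ independent of the host.

\begin{fact}\label{fact:denominator}
For all $k$ and $q$ there is a number $q'$ with the following property. If $\dim W\le k$ and the given distributions in Lemma~\ref{lem:split} or~\ref{lem:couple} have denominator $q$, then the resulting distributions can be chosen with denominator $q'$.
\end{fact}
\begin{proof}
The given distributions have supports of size at most $q$. So the resulting distributions are the solutions of a linear system with at most $\max\{kq,q^2\}$ unknowns. Apart from non-negativity, total mass one, and the prescribed sum or marginals, each constraint bounds a sum of unknowns by a fraction in $[0,1]$ with denominator at most $2^k$. For fixed $k$ and $q$ there are finitely many such systems, up to renaming the unknowns. Each solvable one has a rational solution. Fix one solution for each, and let $q'$ be a common denominator.
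\end{proof}

\section{Obtaining the embeddings}\label{sec:obtaining}

In this section we prove Theorem~\ref{thm:general}. We assume Setting~\ref{set:main} and fix a spread family $\Phi$.

\subsection{Statements of the auxiliary lemmas}
For a map $\psi$ defined on a set $S\subseteq V(T)$, write
\[
\omega_S(\psi):=\bigwedge_{a\in S}\xi_{\psi(a)}\;.
\]
The order of the factors affects only the sign and plays no role. We say that a distribution on such maps is \emph{$S$-balanced modulo $X$} if it is balanced for $\omega_S$, regarded as a map to $\Lambda^{\bt}(W/X)$. Here $t_c$ is the number of vertices of type $c$ in $S$. Below, $X$ is always the image of a subset of $V(T)\setminus S$, so this ambient space is non-zero.

A \emph{$j$-system} assigns to each $\phi\in\Phi$ a distribution $\nu_{j,\phi}$ on maps $e_j\cup D_j\to V$, with the following properties.
\begin{enumerate}[(P1)]
\item Every map in the support of $\nu_{j,\phi}$ agrees with $\phi$ on $e_j$.
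\item The distribution $\nu_{j,\phi}$ is $D_j$-balanced modulo $\phi(e_j)$.
\item Let $\phi$ be uniform in $\Phi$ and then let $\psi$ be drawn from $\nu_{j,\phi}$. If $i$ is $j$ or a descendant of $j$, then $\psi|_{e_i}$ and $\phi|_{e_i}$ have the same distribution.
\end{enumerate}

The first lemma hands the partial embeddings over from an edge to its parent.

\begin{lemma}\label{lem:transfer}
Let $i$ be a child of $j$, and let $(\nu_{i,\phi})_{\phi\in\Phi}$ be an $i$-system. Then there are distributions $(\mu_{i,\phi})_{\phi\in\Phi}$ on maps $e_i\cup D_i\to V$ such that
\begin{enumerate}[(a)]
\item every map in the support of $\mu_{i,\phi}$ agrees with $\phi$ on $f_i$,
\item $\mu_{i,\phi}$ is $(\{a_i\}\cup D_i)$-balanced modulo $\phi(e_j)$, and
\item $\sum_{\phi\in\Phi}\mu_{i,\phi}=\sum_{\phi\in\Phi}\nu_{i,\phi}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:system}
There is a $1$-system all of whose distributions have denominator $\lambda$, where $\lambda$ depends only on $k$.
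\end{lemma}

\subsection{Proof of Theorem~\ref{thm:general}}
Take the $1$-system of Lemma~\ref{lem:system}. Let $\Psi$ contain each map $\psi:V(T)\to V$ with multiplicity $\lambda\sum_{\phi}\nu_{1,\phi}(\psi)$. By~(P3), the restrictions of these maps to the edges of $T$ have the required multiplicities.

Let $\psi$ be in the support of $\nu_{1,\phi}$. By~(P1), it is injective on $e_1$. By~(P2), the product $\omega_{D_1}(\psi)$ is non-zero in $\Lambda(W/\psi(e_1))$. So the values of $\psi$ on $D_1=V(T)\setminus e_1$ are distinct and lie outside $\psi(e_1)$. Hence $\psi$ is injective.\qed

\subsection{Proof of Lemma~\ref{lem:transfer}}
We treat each map $g:f_i\to V$ with $\Phi_g\ne\emptyset$ separately. Set
\[
m:=|\Phi_g|\;,\qquad N:=N_i(a_i)\;,\qquad N':=N_i(b_i)\;,\qquad S:=\{a_i\}\cup D_i\;.
\]
The space $\overline W:=W/g(f_i)$ has dimension $k$. Its summands corresponding to the types of $a_i$ and $b_i$ have dimensions $N$ and $N'$, respectively.

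We first cut $\Phi_g$ into blocks of bounded size. Write down each member of $\Phi_g$ exactly $N$ times, and order this list so that entries with the same value at $a_i$ are consecutive. By Definition~\ref{def:spread}(ii), each value occupies at most $m$ positions. For $h\in[m]$, let $\mathcal A_h$ consist of the entries whose position is congruent to $h$ modulo $m$. Then $\mathcal A_h$ has $N$ members, with distinct values at $a_i$, and each member of $\Phi_g$ lies in exactly $N$ blocks. In the same way we get blocks $\mathcal B_1,\ldots,\mathcal B_m$, each having $N'$ members with distinct values at $b_i$, such that each member of $\Phi_g$ lies in exactly $N'$ of them.

By Definition~\ref{def:spread}(i), all these values lie outside $g(f_i)$. Therefore the vectors $\xi_{\phi(a_i)}$ with $\phi\in\mathcal A_h$ form a basis of a summand of $\overline W$, and so do the vectors $\xi_{\phi(b_i)}$ with $\phi\in\mathcal B_h$. Note also that for $\phi\in\Phi_g$,
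\[
\overline W/\xi_{\phi(a_i)}=W/\phi(e_i)\qquad\text{and}\qquad
\overline W/\xi_{\phi(b_i)}=W/\phi(e_j)\;.
\]

By~(P1), (P2) and Lemma~\ref{lem:join}, the distribution
\[
\sigma_h:=\frac1N\sum_{\phi\in\mathcal A_h}\nu_{i,\phi}
\]
is $S$-balanced modulo $g(f_i)$. The set $S$ is disjoint from $f_i\cup\{b_i\}$, so it has fewer than $N'$ vertices of the type of $b_i$. Thus Lemma~\ref{lem:split} gives
\[
\sigma_h=\frac1{N'}\sum_{\phi\in\mathcal B_h}\sigma_{h,\phi}\;,
\]
where $\sigma_{h,\phi}$ is $S$-balanced modulo $\phi(e_j)$. For $\phi\in\Phi_g$ we set
\[
\mu_{i,\phi}:=\frac1{N'}\sum_{h\,:\,\phi\in\mathcal B_h}\sigma_{h,\phi}\;.
\]
All the maps involved extend $g$, which gives~(a). Each $\mu_{i,\phi}$ is an average of balanced distributions, which gives~(b). Finally, $\sum_{\phi\in\Phi_g}\mu_{i,\phi}=\sum_h\sigma_h=\sum_{\phi\in\Phi_g}\nu_{i,\phi}$, which gives~(c).\qed

\subsection{Proof of Lemma~\ref{lem:system}}
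We construct a $j$-system for $j=k,k-1,\ldots,1$. If $j$ has no children, then $D_j=\emptyset$, and we let $\nu_{j,\phi}$ be concentrated on $\phi|_{e_j}$. Property~(P2) holds because the empty product spans the one-dimensional ambient space.

Otherwise, apply Lemma~\ref{lem:transfer} to each child $i$ of $j$. Fix $\phi\in\Phi$. Recall that the sets $\{a_i\}\cup D_i$ partition $D_j\subseteq V(T)\setminus e_j$. So we can apply Lemma~\ref{lem:couple} repeatedly in the space $W/\phi(e_j)$. This couples the distributions $\mu_{i,\phi}$ so that the joint distribution of the maps $\psi_i$ is balanced for $\bigwedge_i\omega_{\{a_i\}\cup D_i}(\psi_i)$.

The domain of $\psi_i$ meets $e_j$ in $f_i$, where $\psi_i$ agrees with $\phi$, and outside $e_j$ the domains are disjoint. Hence $\phi|_{e_j}$ and the maps $\psi_i$ combine to a single map on $e_j\cup D_j$. Let $\nu_{j,\phi}$ be its distribution. Then~(P1) and~(P2) hold. Property~(P3) holds for $e_j$ by~(P1). For the other edges it follows from Lemma~\ref{lem:transfer}(c) and from~(P3) for the children.

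It remains to control the denominators. Each index $i\ge2$ accounts for at most four rounds: forming the averages $\sigma_h$, splitting them, forming the averages $\mu_{i,\phi}$, and one coupling. Within a round, the operations for different $g$, $h$ or $\phi$ are carried out separately. Each average involves at most $k$ distributions, and the spaces $\overline W$ and $W/\phi(e_j)$ have dimension at most $k$. So if all distributions have denominator $q$ before a round, then by Fact~\ref{fact:denominator} we can arrange that all have denominator $k!\,q\,q'$ after it. We start with $q=1$, and let $\lambda$ be the result of $4k$ such replacements.\qed

\section{Vertices of small degree}\label{sec:small}

We now prove Theorem~\ref{thm:rooted}. It is the case $r=2$ of the following statement.

\begin{theorem}\label{thm:rootedgeneral}
Let $N\ge k$ be an integer, let $T$ be a tight $r$-tree with edges $e_1,\ldots,e_k$, and let $H$ be an $r$-uniform hypergraph. Set
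\[
m:=N-k+1\qquad\text{and}\qquad Z:=(r-1)!\sum_{f\in\partial H}\max\{N-\deg(f),0\}\;.
\]
Then all but at most $(k-1)Z/m$ of the bijections from $e_1$ onto an edge of $H$ extend to an embedding of $T$ in $H$.
\end{theorem}

As $N\to\infty$, this gives the bound $e(H)\le\frac{k-1}r|\partial H|$ for $T$-free hypergraphs. That bound was conjectured by Kalai and is already known, see~\cite{Count}.

\subsection{Two lemmas on ideals}
A small neighbourhood does not contain a basis, so some dimension may be lost there. We bound the loss by tracking $m$ consecutive degrees of an ideal at once.

There is only one type in this section. For a homogeneous ideal $I$ of $\Lambda U$, write $I_n:=I\cap\Lambda^nU$. For $0\le t\le\dim U-m+1$ set
\[
\theta_t(I):=\sum_{n=t}^{t+m-1}\big(1-\rho(I_n)\big)\;.
\]
Thus $\theta_t(\Lambda U)=0$ and $\theta_t(0)=m$, and enlarging $I$ does not increase $\theta_t(I)$. By Fact~\ref{fact:leading}, in any basis the collection $\LL(I)$ is closed under taking supersets, and $\rho(I_n)$ is the proportion of the $n$-sets that lie in $\LL(I)$.

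\begin{lemma}\label{lem:product}
Let $I$ and $J$ be homogeneous ideals of $\Lambda U$, and let $s,t\ge0$ satisfy $s+t+m-1\le\dim U$. Then $\theta_{s+t}(IJ)\le\theta_s(I)+\theta_t(J)$.
\end{lemma}
\begin{proof}
Fix a basis, which determines the leading sets, and arrange its indices in a uniformly random sequence. Let $\sigma$ be the least number in $\{0,\ldots,m-1\}$ such that the first $s+\sigma$ indices form a set of $\LL(I)$, and let $\sigma:=m$ if there is none. Then $\mathbf E\sigma=\theta_s(I)$. Define $\sigma^*$ in the same way from $IJ$ and $s+t$.

For $0\le n<m$, let $\mathcal E_n$ be the event that $\sigma+n<m$ and that the $t+n$ indices following position $s+\sigma$ do not form a set of $\LL(J)$. If $\sigma+n<m$ and $\mathcal E_n$ fails, then $\sigma^*\le\sigma+n$ by Fact~\ref{fact:leading}. Since also $\sigma^*\le m$, we get
\[
\sigma^*\le\sigma+\sum_{n=0}^{m-1}\mathbf 1_{\mathcal E_n}\;.
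\]

For a sequence in $\mathcal E_n$, move the block of $t+n$ indices just described to the front. This operation is injective on $\mathcal E_n$. Indeed, after deleting the first $t+n$ indices of the new sequence we can read off $\sigma$ from what remains, and so put the block back. The first $t+n$ indices of the new sequence do not form a set of $\LL(J)$. Hence $\mathbf P(\mathcal E_n)\le1-\rho(J_{t+n})$. Taking expectations finishes the proof.
\end{proof}

\begin{lemma}\label{lem:loss}
Let $\dim U=N$ and $1\le t\le k-1$. Let $w_1,\ldots,w_d\in U$ be such that any $\min\{d,N\}$ of them are linearly independent. Then every homogeneous ideal $I$ of $\Lambda U$ satisfies
\[
\sum_{i=1}^d\theta_t\big(\pi_{w_i}(I)\big)\le
\sum_{i=1}^d\theta_{t-1}\big(\iota_{w_i}^{-1}(I)\big)+\max\{N-d,0\}\;.
\]
\end{lemma}
\begin{proof}
The case $d>N$ follows from the case $d=N$ by averaging over the $N$-subsets of $[d]$. So let $d\le N$, and extend the vectors to a basis $w_1,\ldots,w_N$.

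Let $P_i(n)$ be the proportion of members of $\LL(I)$ among the $n$-sets that contain $i$, and let $Q_i(n)$ be their proportion among the $n$-sets that avoid $i$. By Fact~\ref{fact:count},
\[
\theta_t\big(\pi_{w_i}(I)\big)-\theta_{t-1}\big(\iota_{w_i}^{-1}(I)\big)\le
\Delta_i:=\sum_{n=t}^{t+m-1}\big(P_i(n)-Q_i(n)\big)\;.
\]
In this sum we have $1\le n\le N-1$, so double counting gives $\sum_{i=1}^NP_i(n)=N\rho(I_n)=\sum_{i=1}^NQ_i(n)$. Therefore $\sum_{i=1}^N\Delta_i=0$.

Since $\LL(I)$ is closed under supersets, $P_i(n)\ge Q_i(n-1)$. So $\Delta_i\ge Q_i(t-1)-Q_i(t+m-1)\ge-1$ for every $i$. We conclude that $\sum_{i\le d}\Delta_i=-\sum_{i>d}\Delta_i\le N-d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rootedgeneral}}
Let $W:=\RR^{N+r-1}$. As in Setting~\ref{set:main}, choose vectors $\xi_x\in W$ for $x\in V(H)$ such that any $N+r-1$ or fewer are linearly independent. We keep the notation $W/X$ and $\omega_S(\psi)$.

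Let $\mathcal G_j$ be the set of bijections from $e_j$ onto an edge of $H$. An \emph{extension} of $g\in\mathcal G_j$ is a map $\psi:e_j\cup D_j\to V(H)$ that agrees with $g$ on $e_j$ and sends $e_i$ onto an edge of $H$ for each descendant $i$ of $j$. It need not be injective. Let $I(j,g)$ be the ideal of $\Lambda(W/g(e_j))$ generated by the products $\omega_{D_j}(\psi)$ over all extensions $\psi$ of $g$. We show by downward induction on $j$ that
\begin{equation}\label{eq:Theta}
\Theta_j:=\sum_{g\in\mathcal G_j}\theta_{|D_j|}\big(I(j,g)\big)\le|D_j|\,Z\;.
\end{equation}
If $j$ has no children, then each $I(j,g)$ is the whole algebra, and $\Theta_j=0$.

Let $i$ be a child of $j$ and set $t_i:=|D_i|+1\le k-1$. Consider a bijection $h$ from $f_i$ onto a member of $\partial H$. Each vertex $x$ that completes $h(f_i)$ to an edge gives a map $h_x\in\mathcal G_i$ with $h_x(a_i)=x$. The space $W/h(f_i)$ has dimension $N$. Let $J(i,h)$ be the ideal of $\Lambda(W/h(f_i))$ generated by the spaces $\iota_{\xi_x}(I(i,h_x))$ over all these $x$. Then $\iota_{\xi_x}^{-1}(J(i,h))\supseteq I(i,h_x)$, so Lemma~\ref{lem:loss} gives
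\[
\sum_x\theta_{t_i}\big(\pi_{\xi_x}(J(i,h))\big)\le
\sum_x\theta_{|D_i|}\big(I(i,h_x)\big)+\max\{N-\deg(h(f_i)),0\}\;.
\]
The pairs $(h,x)$ correspond bijectively to $\mathcal G_i$. They also correspond bijectively to $\mathcal G_j$, by sending $b_i$ to $x$. For $g\in\mathcal G_j$ write $K(i,g):=\pi_{\xi_{g(b_i)}}\big(J(i,g|_{f_i})\big)$. Summing over $h$, we obtain
\begin{equation}\label{eq:child}
\sum_{g\in\mathcal G_j}\theta_{t_i}\big(K(i,g)\big)\le\Theta_i+Z\le t_iZ\;.
\end{equation}

An extension of $g\in\mathcal G_j$ is chosen independently on the sets $\{a_i\}\cup D_i$. Hence $I(j,g)$ is the product of the ideals $K(i,g)$ over the children $i$ of $j$. We have $\sum_it_i=|D_j|$ and $|D_j|+m-1\le N-1=\dim W/g(e_j)$. So Lemma~\ref{lem:product} applies, and together with~\eqref{eq:child} it gives~\eqref{eq:Theta}.

Finally, suppose that $g\in\mathcal G_1$ does not extend to an embedding of $T$. Then every extension $\psi$ of $g$ repeats a value, so $\omega_{D_1}(\psi)=0$ in $\Lambda(W/g(e_1))$. Thus $I(1,g)=0$, and $g$ contributes $m$ to $\Theta_1$. All contributions are non-negative, and $\Theta_1\le(k-1)Z$ by~\eqref{eq:Theta}. So there are at most $(k-1)Z/m$ such maps $g$.\qed

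\end{document}
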